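\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{fact}[theo]{Fact}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newenvironment{defi}{\begin{definition}\rm}{\end{definition}}
\newenvironment{exam}{\begin{example}\rm}{\end{example}}
\newenvironment{proo}{{\flushleft\bf Proof :}}{\hfill$\square$\vspace{2mm}}

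\begin{document}

\title{Real rational curves on minuscule homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Shapiro theorem for rational curves of every degree on every
minuscule homogeneous variety. Quantum cohomology attaches a Wronskian to
such a curve, and the curve is real as soon as its Wronskian is real with
all its roots in an explicit sector. We then construct, from positive
weights on the quiver of the variety, an open set of interpolation problems
whose solutions are all real and transverse. The proofs are uniform and
apply to the two exceptional minuscule varieties. The theorem of Mukhin,
Tarasov and Varchenko is a limit of the case of degree zero.
\end{abstract}

\section{Introduction}

The structure constants of the quantum cohomology ring of a homogeneous
space count rational curves. For minuscule spaces this ring was described
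in a uniform way by Chaput, Manivel and Perrin \cite{CMP}. The curves being
counted are complex, and one would like to know which real incidence
conditions make all of them real.

For classical Schubert calculus on Grassmannians, the main answer is the
conjecture of B.~and M.~Shapiro, proved by Mukhin, Tarasov and Varchenko
with the Bethe ansatz \cite{MTV}: a space of polynomials whose Wronskian
has only real roots is real. Purbhoo deduced the analogous statement for
spinor varieties \cite{Pur}, while it fails for Lagrangian Grassmannians
\cite{So2}. In positive degree, Sottile showed that hyperplane conditions on
a Grassmannian can be chosen so that all the curves are real \cite{So1}.
His conditions lie in an unspecified neighbourhood of a degenerate
configuration.

Here we obtain explicit statements, in all degrees and for all minuscule
varieties: Grassmannians, spinor varieties, even dimensional quadrics, the
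Cayley plane and the Freudenthal variety. Let $X\subset\PP V$ be one of
them, other than $\PP^1$, with its split real structure. Let $h$ be its
index and $H$ its hyperplane class. The weight vectors $v_\mu$ of $V$
correspond to the Schubert classes $\sigma_\mu$. We denote by $|\mu|$ the
codimension of $\sigma_\mu$, and by $\Omega^\mu$ and $\Omega_\mu$ the
opposite Schubert cells through $[v_\mu]$, of codimension and dimension
$|\mu|$ respectively.

At $q=1$, quantum multiplication by $H$ has a positive left eigenvector
$(\ell_\mu)$, unique up to scale. Write a morphism $f:\PP^1\to X$ as
$\sum p_\mu(z)v_\mu$ with coprime polynomials $p_\mu$. Its {\it Wronskian}
is the polynomial
$$W_f(s)=\sum_\mu \ell_\mu\, s^{|\mu|}\,p_\mu(s^h),$$
defined up to scale. Let $\Sigma=\{s\in\C^*: |\arg s|<\pi/h\}$.

Given $\mu$, $\nu$ and $d\ge0$ such that $m=|\nu|-|\mu|+hd\ge 0$, we say
that $f$ has {\it type} $(\mu,\nu,d)$ if it has degree $d$, if
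$f(0)\in\Omega^\mu$ and if $f(\infty)\in\Omega_\nu$. Let $N_m(\mu,\nu)$ be
the coefficient of $q^d\sigma_\nu$ in $H^{*m}*\sigma_\mu$.

\begin{theo}\label{main1}
If $W_f$ is proportional to a real polynomial with all its roots in the
closure of $\Sigma$, then $f$ is real.

If $P$ is a real polynomial of degree $m$ with all its roots in $\Sigma$,
there are exactly $N_m(\mu,\nu)$ curves of type $(\mu,\nu,d)$ with Wronskian
$s^{|\mu|}P$. They are real, and the Wronski map is \'etale at each of them.
\end{theo}

When $P$ has distinct positive roots $s_1,\dots,s_m$, prescribing the
Wronskian means asking that each $f(s_j^h)$ lie on a given Schubert divisor.
So we get an $m$-parameter family of quantum Schubert problems with only
real solutions. Our second result gives a family of full dimension. To
numbers $z_1>\dots>z_m>0$ and $m$ systems of positive weights on the quiver
of $X$, Definition \ref{positive} attaches real Schubert divisors
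$H_1,\dots,H_m$. We call $(z_j,H_j)_j$ a {\it positive configuration}. These
form an open subset of the space of all real configurations.

\begin{theo}\label{main2}
For every positive configuration, there are exactly $N_m(\mu,\nu)$ curves
$f$ of type $(\mu,\nu,d)$ such that $f(z_j)\in H_j$ for $1\le j\le m$. All
of them are real, and the $m$ conditions are transverse at each of them.
\end{theo}

The sector of Theorem \ref{main1} is a multiplicative analogue of the strip
found in \cite{MTV2} for discrete Wronskians with imaginary step. Theorem
\ref{main2} is a quantum counterpart of the secant conjecture \cite{GP} and
of its totally positive form \cite{Karp}. For Schubert divisors on
Grassmannians, the secant conjecture was proved by Karp and Purbhoo
\cite{KP}. Note the scope of both theorems. The Schubert conditions at $0$
and $\infty$ are arbitrary, but the other ones have codimension one. We do
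not prove reality for three or more arbitrary Schubert conditions.

The proofs do not use the Bethe ansatz. We show that a real solution is
always transverse, so that the number of real solutions is constant in our
families. This number is then computed by a degeneration in the manner of
\cite{So1}. As in Laumon's work on the global nilpotent cone \cite{Lau}, a
failure of transversality produces a rational function $\Phi$ with
nilpotent values in the Lie algebra. Everything comes down to proving that
$\Phi=0$. For Theorem \ref{main1} we use a residue identity, see Proposition
\ref{etale}. For Theorem \ref{main2} we move the configuration along the
flow of $\Phi$ and observe that the mirror superpotential of $X$ varies
linearly, see Proposition \ref{transverse}.

\tableofcontents

\section{Minuscule varieties and the cyclic element}

We first write the quantum Chevalley operator as an element of the Lie
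algebra, and collect what we need about its centralizer.

\subsection{First properties}

Every minuscule variety is minuscule for a simply laced group. So let $\g$
be a simply laced simple Lie algebra of rank $r\ge2$, with simple roots
$\alpha_1,\dots,\alpha_r$, highest root $\theta=\sum a_i\alpha_i$ and
Coxeter number $h\ge3$. We normalize the invariant form by
$(\alpha,\alpha)=2$ and use it to identify a Cartan subalgebra with its
dual. Let $\omega=\omega_p$ be a minuscule fundamental weight and $V$ the
corresponding module. Let $G\subset GL(V)$ be the connected group with Lie
algebra $\g$, let $B=TU$ and $B^-=TU^-$ be the standard opposite Borel
subgroups, and put $\widehat G=\C^*G$. Then $X=G[v_\omega]$ has index $h$
\cite[2.1]{CMP}. We denote by $\widehat X\subset V$ its closed cone.

The module $V$ has a basis of weight vectors $v_\mu$ on which the Chevalley
generators $x_i,y_i$ act by
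\begin{equation}\label{action}
y_iv_\mu=v_{\mu-\alpha_i}\ \text{ if }(\mu,\alpha_i)=1,\qquad
x_iv_\mu=v_{\mu+\alpha_i}\ \text{ if }(\mu,\alpha_i)=-1,
\end{equation}
and by zero otherwise. This basis defines the real structures of $V$, $X$
and $\g$. The integer $|\mu|$ is the height of $\omega-\mu$, and
$\Omega^\mu=B^-[v_\mu]$, $\Omega_\mu=B[v_\mu]$.

For $x=g[v_\omega]\in X$, let $\fp_x\subset\g$ be its stabilizer and
$\fn_x=\fp_x^\perp$ the nilradical, which we identify with $T_x^*X$. An
element $a\in\fp_x$ acts on the line $x$ by the scalar $(\Ad(g)\omega,a)$,
and $\Ad(g)\omega$ acts on $\fn_x$ as the identity. The essential property
is that $\fn_x$ is {\it abelian}.

\begin{lemm}
Put $\alpha_0=-\theta$. There are root vectors $y_0\in\g_\theta$ and
$x_0\in\g_{-\theta}$ such that (\ref{action}) also holds for $i=0$.
\end{lemm}

\begin{proo}
Let $y$ span $\g_\theta$, and write $yv_\mu=c_\mu v_{\mu+\theta}$ when
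$(\mu,\theta)=-1$. If such a $\mu$ is not the lowest weight, choose $i\ge 1$
with $(\mu,\alpha_i)=1$. As $\theta$ is dominant, we have
$(\mu-\alpha_i,\theta)=-1$, and $[x_i,y]=0$ gives $c_\mu=c_{\mu-\alpha_i}$.
So the $c_\mu$ are all equal. Rescale $y$ to get $y_0$, and complete it to
an $\mathfrak{sl}_2$-triple to get $x_0$.
\end{proo}

The {\it quantum Hasse diagram} has the weights of $V$ as vertices, and an
arrow $\mu\to\mu-\alpha_i$ whenever $0\le i\le r$ and $(\mu,\alpha_i)=1$. The
quantum Chevalley formula \cite{FW}, \cite[4.1]{CMP} says that
multiplication by $H$ in the Schubert basis is the matrix
$y_1+\dots+y_r+qy_0$; it is stated in this form in \cite{LT}. Thus
$N_m(\mu,\nu)$ is the number of paths of length $m$ from $\mu$ to $\nu$.
We take this as its definition for all $m\ge0$.

Define $D(s)\in\widehat G$ by $D(s)v_\mu=s^{|\mu|}v_\mu$. Its adjoint action
multiplies a root vector of height $k$ by $s^{-k}$. Let $\zeta=e^{2i\pi/h}$
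and $\sigma=\Ad D(\zeta)$. The $\zeta$-eigenspace of $\sigma$ is spanned by
$y_0,\dots,y_r$. For a matrix function $g(z)$ we put
$$\check g(s)=D(s)\,g(s^h)\,D(s)^{-1}.$$

\begin{lemm}\label{contract}
Let $g$ be a holomorphic germ at $0$ with values in $\widehat G$, such that
$g(0)\in U^-$. Then $\check g$ is holomorphic at $0$, and
$$\check g(s)=1+s\sum_{i=0}^r\chi_i(g)\,y_i+O(s^2)$$
for some numbers $\chi_i(g)$. If $g$ is a germ at $\infty$ with
$g(\infty)\in U$, then $\check g(s)\to1$ as $s\to\infty$.
\end{lemm}

\begin{proo}
Write $g(z)=g(0)\exp(za(z))$. The heights of the roots are at most $h-1$ in
absolute value, so $\check g$ is holomorphic at $0$ with value $1$. Since
$\check g(\zeta s)=\sigma(\check g(s))$, its derivative at $0$ is in the
$\zeta$-eigenspace of $\sigma$. The case of $\infty$ is symmetric.
\end{proo}

\subsection{The cyclic element}

Let $\Lambda=y_0+y_1+\dots+y_r$ and let $\ft'$ be its centralizer in $\g$.
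We have $\sigma(\Lambda)=\zeta\Lambda$. In this subsection and in Section
\ref{section_reality}, the word root refers to $\ft'$, and $a_\alpha$ is
the component of $a\in\g$ in the root space of $\alpha$.

The first assertion below is due to Kostant \cite{Kos}. The other two are
Steinberg's description of the eigenvector of a Coxeter element for the
eigenvalue $\zeta$, see \cite{St} or \cite[3.17--3.19]{Hum}.

\begin{fact}\label{coxeter}
(i) The element $\Lambda$ is regular semisimple, and $\sigma$ acts on the
Cartan subalgebra $\ft'$ as a Coxeter element.

(ii) The numbers $\alpha(\Lambda)$ lie on $h$ real lines through the origin,
two consecutive ones making an angle $\pi/h$. Two roots whose values lie on
the same line are proportional or orthogonal.

(iii) Suppose that $c\in\C$ satisfies $\re(c\,\alpha(\Lambda))\ne0$ for all
roots $\alpha$. Then $\sigma|_{\ft'}$ is the product, in some order, of the
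simple reflections of the positive system
$\{\alpha:\re(c\,\alpha(\Lambda))>0\}$.
\end{fact}

The next lemma is the source of the positivity in Theorem \ref{main1}.

\begin{lemm}\label{sign}
(i) The imaginary axis is one of the $h$ lines of Fact \ref{coxeter}.

(ii) Let $\alpha$ be a root and $s\ne0$, with $s\alpha(\Lambda)\in i\R$. Then
$s^h$ is real. If $a\in\g$ is such that $\Ad D(s)^{-1}a$ is real, then
$(a_\alpha,a_{-\alpha})\ge0$, with equality only if $a_\alpha=0$.
\end{lemm}

\begin{proo}
Let $b$ be a real regular semisimple element and $b_0$ its hyperbolic part.
Since the real form is split, $b_0$ is conjugate over $\R$ into the standard
split Cartan subalgebra. So its centralizer $\mathfrak l$ is a split real
reductive algebra. It contains $b$, and its roots relative to the
centralizer of $b$ are those taking an imaginary value on $b$.

(i) Take $b=\Lambda$. If no $\alpha(\Lambda)$ were imaginary, $\mathfrak l$
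would be a split Cartan subalgebra and all the $\alpha(\Lambda)$ would be
real. This is impossible, since they form a set stable under multiplication
by $\zeta$, and $h\ge3$.

(ii) By (i), the argument of $s$ is a multiple of $\pi/h$, so $s^h$ is real.
Take
$$b=s\Ad D(s)^{-1}\Lambda=s^hy_0+y_1+\dots+y_r,$$
and transport the root spaces by $\Ad D(s)^{-1}$. By Fact \ref{coxeter} (ii),
the derived algebra of $\mathfrak l$ is a sum of copies of
$\mathfrak{sl}_2$. It is split, so each copy is defined over $\R$ with real
form $\mathfrak{sl}_2(\R)$. In the copy attached to $\alpha$, the component
of $b$ is a nonzero elliptic element. Its orthogonal in this copy is the sum
of the root spaces of $\pm\alpha$. This plane is therefore defined over $\R$,
and the invariant form is positive definite on its real points. The
orthogonal projection of the real element $\Ad D(s)^{-1}a$ to this plane has
square $2(a_\alpha,a_{-\alpha})$.
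\end{proo}

The elements $y_0,\dots,y_r$ generate $\g$, so the quantum Hasse diagram is
strongly connected. By the Perron--Frobenius theorem, the spectral radius
$\lambda$ of $\Lambda$ on $V$ is a simple eigenvalue. There is a linear form
$\ell$ with $\ell\circ\Lambda=\lambda\ell$ and $\ell_\mu=\ell(v_\mu)>0$ for
all $\mu$. As $\lambda$ is simple, $\ell$ is dual to a weight $\omega'$ of
$\ft'$ in $V$. All the weights are extremal, so $\ell=0$ defines a translate
of the Schubert divisor. The nilradical $\fu$ of the stabilizer of $[\ell]$
is the sum of the root spaces with $(\omega',\alpha)=-1$.

\begin{lemm}\label{perron}
(i) If $\alpha$ is a root of $\fu$ and $s\in\Sigma$, then
$\re(s\alpha(\Lambda))<0$.

(ii) There is $a\in\g$ such that $\ell\circ D(\zeta)=\ell\circ a$.
\end{lemm}

\begin{proo}
(i) Since $\omega'+\alpha$ is a weight, $|\lambda+\alpha(\Lambda)|\le\lambda$.
As $\alpha(\Lambda)\ne0$, its real part is negative. Lemma \ref{sign} (i)
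then gives $|\arg(-\alpha(\Lambda))|\le\pi/2-\pi/h$.

(ii) Apply Fact \ref{coxeter} (iii) with a general $c\in\Sigma$. By (i), the
weight $\omega'$ is dominant for this positive system, hence fundamental. In
a product of all the simple reflections exactly one factor moves it. Thus
$\omega'\circ\sigma=\omega'-\beta$ for some root $\beta$, and necessarily
$(\omega',\beta)=1$. If $a$ spans the root space of $\beta$, both
$\ell\circ D(\zeta)$ and $\ell\circ a$ are nonzero and dual to the weight
$\omega'-\beta$. So they are proportional.
\end{proo}

\section{The Wronski map of rational curves}

In this section we show that the Wronski map is finite and compute its
degree. For Grassmannians, the degree of the spaces of curves below was
found by Ravi, Rosenthal and Wang \cite{RRW}.

\subsection{Equivariant curves}

For $j\in\Z/h\Z$, let $V_j$ be the span of the $v_\mu$ with $|\mu|\equiv j$.

\begin{defi}
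For weights $\mu,\nu$ and $m\ge0$, let $M_m(\mu,\nu)$ be the variety of
polynomials $F(s)=F_0+F_1s+\dots+F_ms^m$ such that
\begin{itemize}
\item $F(s)\in\widehat X-\{0\}$ for all $s\in\C$;
\item $F_j\in V_{|\mu|+j}$ for all $j$, that is,
$F(\zeta s)=\zeta^{-|\mu|}D(\zeta)F(s)$;
\item $F_0\in\C v_\mu$ and $F_m=v_\nu$.
\end{itemize}
The {\it Wronski map} sends $F$ to the monic polynomial
$\Wr(F)=\ell(F(s))/\ell_\nu$.
\end{defi}

This variety is empty unless $m=|\nu|-|\mu|+hd$ for some integer $d$.

\begin{lemm}\label{dictionary}
Up to a constant factor, the formula $F(s)=s^{-|\mu|}D(s)f(s^h)$ identifies
the variety of curves of type $(\mu,\nu,d)$ with $M_m(\mu,\nu)$, and $W_f$
with $s^{|\mu|}\Wr(F)$.
\end{lemm}

\begin{proo}
Let $f$ have type $(\mu,\nu,d)$. Near $0$ we can write $f(z)=c\,g(z)v_\mu$,
with $c\in\C^*$ and $g$ as in Lemma \ref{contract}. Hence
$D(s)f(s^h)\sim c\,s^{|\mu|}v_\mu$ as $s\to0$. In the same way,
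$D(s)f(s^h)\sim c's^{|\nu|+hd}v_\nu$ as $s\to\infty$. So $F/c'$ belongs to
$M_m(\mu,\nu)$.

Conversely, for $F\in M_m(\mu,\nu)$, the vector $s^{|\mu|}D(s)^{-1}F(s)$ is a
Laurent polynomial in $z=s^h$ with no zero on $\C^*$. Write it $z^jf(z)$,
where $f$ is a polynomial and $f(0)\ne0$. Then $f$ is a curve of some type.
Comparing the leading terms at $0$ and $\infty$ shows that $j=0$ and that
this type is $(\mu,\nu,d)$.
\end{proo}

\begin{lemm}\label{leading}
Let $F\ne0$ be a polynomial with values in $\widehat X$, such that
$F(\zeta s)=cD(\zeta)F(s)$ for a constant $c$. Then its lowest and highest
nonzero coefficients are multiples of vectors $v_\mu$. In particular
$\ell\circ F\ne0$.
\end{lemm}

\begin{proo}
These coefficients lie in $\widehat X$ and are eigenvectors of $D(\zeta)$. No
root of $T$ takes the value $1$ on $D(\zeta)$, so the fixed points of
$D(\zeta)$ in $X$ are those of $T$. Finally, $\ell_\mu\ne0$ for all $\mu$.
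\end{proo}

Let $M=M_m(\mu,\nu)$, and let $\overline M$ be its closure in the projective
space of $V$-valued polynomials of degree at most $m$. Let $\cU$ be the
Zariski open set of monic polynomials of degree $m$ which vanish neither at
$0$ nor on a whole orbit $\{\zeta^js_0: j\in\Z\}$.

\begin{prop}\label{finite}
The variety $M$ is empty or smooth of pure dimension $m$. Its tangent space
at $F$ is the space of $\zeta$-invariant sections of $\varphi^*T_X$, where
$\varphi=[F]:\PP^1\to X$. The Wronski map extends to a finite linear
projection $\overline M\to\PP^m$, and the preimage of $\cU$ is contained
in $M$.
\end{prop}

\begin{proo}
The space of morphisms $\varphi:\PP^1\to X$ of degree $m$ is smooth, with
tangent space $H^0(\varphi^*T_X)$. Those with
$\varphi(\zeta s)=D(\zeta)\varphi(s)$ are the fixed points of a cyclic group,
and $M$ is open and closed in this fixed locus. This gives the smoothness and
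the tangent space.

The morphisms of degree $d$ form a smooth variety of dimension $\dim X+hd$.
So by Lemma \ref{dictionary}, every component of $M$ has dimension at least
$m$. By Lemma \ref{leading}, the linear projection $F\mapsto\ell\circ F$ has
no base point on $\overline M$. It is therefore finite, and $\dim M\le m$.

If $F\in\overline M$ lies over $\cU$, then $F_0$ and $F_m$ are nonzero. If
$F$ had a zero, it would vanish on a whole orbit, and so would $\ell\circ F$.
Hence $F\in M$.
\end{proo}

\subsection{The boundary and the quantum Hasse diagram}

Let $\mu\to\mu_i=\mu-\alpha_i$ be an arrow of the quantum Hasse diagram. For
$t\in\C$ and $F'\in M_{m-1}(\mu_i,\nu)$, put
\begin{equation}\label{psi}
\Psi_i(t,F')=(s+tx_i)F'(s)=s\exp(tx_i/s)F'(s).
\end{equation}
If $F'_0=cv_{\mu_i}$, the constant term of this polynomial is $tcv_\mu$. So
$\Psi_i(t,F')$ belongs to $M_m(\mu,\nu)$ for $t\ne0$, and
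$\Psi_i(0,F')=sF'$ belongs to its closure.

\begin{prop}\label{degree}
For each $m$, there is a monic polynomial $P$ of degree $m$ with positive
roots, such that for all $\mu,\nu$ the fibre of $M_m(\mu,\nu)$ over $P$
consists of $N_m(\mu,\nu)$ real points, at which $\Wr$ is \'etale. In
particular $\overline M$ has degree $N_m(\mu,\nu)$.
\end{prop}

\begin{proo}
The case $m=0$ is clear. Let $P'$ be a solution for $m-1$, and put
$P_\epsilon=(s-\epsilon)P'$. Let $F'\in M_{m-1}(\mu_i,\nu)$ lie over $P'$.
The monic polynomial $\ell(\Psi_i(t,F''))/\ell_\nu$ equals $s\Wr(F'')$ for
$t=0$, and its constant term is $t$ times a nonvanishing function of $F''$.
As a function of $(t,F'')$, it is therefore a local isomorphism at $(0,F')$,
defined over $\R$. For small $\epsilon>0$ it takes the value $P_\epsilon$ at
a unique nearby point. This point is real, and $t\ne0$ there. We obtain in
this way $\sum_iN_{m-1}(\mu_i,\nu)=N_m(\mu,\nu)$ real points over
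$P_\epsilon$ at which $\Wr$ is \'etale. They are distinct, since their limits
$sF'$ are.

Let us check that there are no others for small $\epsilon$. Take
$\epsilon_k\to0$ and $F^k\in M_m(\mu,\nu)$ over $P_{\epsilon_k}$. By
Proposition \ref{finite} we may suppose that $F^k$ converges. By Lemma
\ref{leading} the limit is $sF'$, where $F'$ is a point over $P'$ of some
$M_{m-1}(\mu',\nu)$.

The coefficient $F_1^k$ is tangent to $\widehat X$ at $v_\mu$ and belongs to
$V_{|\mu|+1}$. So it is a combination of the $y_jv_\mu$, and in the limit we
get $\mu'=\mu_i$ for some arrow. We have $x_iv_\mu=0$ and
$x_iy_jv_\mu=\delta_{ij}v_\mu$. Hence there are numbers $t_k\to0$ with
$t_kx_iF_1^k=F_0^k$, and
$$F'^k=s^{-2}(s-t_kx_i)F^k$$
is a polynomial. It tends to $F'$. By Lemma \ref{leading} it belongs to
$M_{m-1}(\mu_i,\nu)$ for large $k$. Since $F^k=\Psi_i(t_k,F'^k)$, this is one
of the points already constructed.
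\end{proo}

\section{From transversality to reality}\label{section_reality}

We now prove Theorem \ref{main1}. The main step is that the Wronski map is
\'etale at every real point whose Wronskian has its roots in $\Sigma$.

\subsection{Obstructions to transversality}

Let $F\in M$ be real and let $\varphi=[F]$. We view $\varphi^*T^*_X$ as the
subbundle of the trivial bundle $\g$ with fibres $\fn_{\varphi(s)}$. Observe
that the sectors $\zeta^j\Sigma$, for $j\in\Z/h\Z$, are pairwise disjoint.

\begin{lemm}\label{higgs}
Let $Z\subset\Sigma$ be finite. Let $(\pi_a)_{a\in Z}$ be principal parts of
meromorphic sections of $\varphi^*T_X^*$, forming a family invariant under
complex conjugation. Suppose that
$$\sum_{a\in Z}\Res_a\,\langle\pi_a,\xi\rangle\,\frac{ds}{s}=0
\qquad\text{for all }\xi\in T_FM.$$
Then there is a real rational function $\Phi$ with values in $\g$ such that
\begin{itemize}
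\item $\Phi(s)\in\fn_{\varphi(s)}$ and $\Phi(\zeta s)=\sigma\Phi(s)$;
\item $\Phi(0)=\Phi(\infty)=0$;
\item $\Phi$ has principal part $\pi_a$ at $a\in Z$, and has no pole outside
the sets $\zeta^jZ$.
\end{itemize}
\end{lemm}

\begin{proo}
Translate the $\pi_a\,ds/s$ by the powers of $\zeta$. We get an invariant
family of principal parts of $\varphi^*T_X^*\otimes K_{\PP^1}$. The sum of
the residues defines an invariant linear form on $H^0(\varphi^*T_X)$. By
hypothesis it vanishes on the invariant sections, so it is zero. By Serre
duality, our family comes from a global meromorphic section. This section is
unique, because $\g\otimes K_{\PP^1}$ has no nonzero holomorphic section. It
is therefore invariant and real. Write it $\Phi\,ds/s$. Its regularity at $0$
and $\infty$ means that $\Phi$ vanishes there.
\end{proo}

\subsection{A residue identity}

\begin{prop}\label{etale}
Let $F\in M$ be real, and suppose that all the roots of $P=\Wr(F)$ lie in
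$\Sigma$. Then $\Wr$ is \'etale at $F$.
\end{prop}

\begin{proo}
Let $Z$ be the set of roots of $P$. Every real linear form on the polynomials
$Q$ of degree less than $m$ can be written
$$Q\longmapsto\sum_{a\in Z}\Res_a\frac{RQ}{P}\,\frac{ds}{s}$$
for a unique real polynomial $R$ of degree less than $m$. Suppose that this
form vanishes on the image of $d\Wr$. We must prove that $R=0$.

\smallskip
{\it Construction of $\Phi$.} Define a real rational function $E$ with values
in $\g$ by
$$(E(s),b)=\frac{\ell(bF(s))}{\ell(F(s))},\qquad b\in\g.$$
If $b$ stabilizes $[\ell]$, the right hand side equals $(\omega',b)$. Hence
\begin{equation}\label{polar}
E(s)-\omega'\in\fu.
\end{equation}
Write locally $\varphi(s)=g(s)[v_\omega]$, with $g$ holomorphic. Taking
$b\in\fp_{\varphi(s)}$, we see in the same way that
$E(s)-\Ad(g(s))\omega\in\fn_{\varphi(s)}$. As this algebra is abelian, it
follows that
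\begin{equation}\label{grading}
[E(s),b]=b\qquad\text{for all }b\in\fn_{\varphi(s)}.
\end{equation}
Moreover $E-\Ad(g)\omega$ is a local meromorphic section of
$\varphi^*T_X^*$. Its pairing with $\xi\in T_FM$ has the same principal part
as $d\Wr(\xi)/P$. So Lemma \ref{higgs} applies to the principal parts of
$R\cdot(E-\Ad(g)\omega)$. It gives a function $\Phi$ such that $\Phi-RE$ is
regular on $Z$.

\smallskip
{\it The poles of $\Phi$.} By (\ref{polar}), the principal parts of $\Phi$
along $Z$ lie in $\fu$. The product $s\alpha(\Lambda)$ does not change when
$(\alpha,s)$ is replaced by $(\sigma\alpha,\zeta s)$. So Lemma \ref{perron}
(i) shows that, for every root $\alpha$, all the poles of $\Phi_\alpha$ lie
in the open half-plane
$$\Pi_\alpha=\{s:\re(s\alpha(\Lambda))<0\}.$$
In particular $\Phi_{-\alpha}$ is regular on the closure of $\Pi_\alpha$. The
function $w_\alpha=(\Phi_\alpha,\Phi_{-\alpha})$ has no pole on the boundary
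of $\Pi_\alpha$, and is $O(s^{-2})$ at infinity. The residue theorem gives
$$\frac1{2\pi}\int_\R w_\alpha\Big(\frac{iy}{\alpha(\Lambda)}\Big)\,dy
=\sum_{a\in\Pi_\alpha}\Res_a\,\alpha(\Lambda)\,w_\alpha(s)\,ds.$$
Sum over all roots. The $h$ sets $\zeta^jZ$ contribute equally, and only the
roots of $\fu$ contribute along $Z$. If $\Phi_\fu$ denotes the component of
$\Phi$ in $\fu$, we obtain
\begin{equation}\label{identity}
\frac1{2\pi}\sum_\alpha\int_\R w_\alpha\Big(\frac{iy}{\alpha(\Lambda)}\Big)\,dy
=h\sum_{a\in Z}\Res_a\,([\Lambda,\Phi_\fu],\Phi)\,ds.
\end{equation}

\smallskip
{\it The right hand side vanishes.} Near $a\in Z$, write
$\Phi_\fu=R\cdot(E-\omega')+\Phi'$, where $\Phi'$ is regular with values in
$\fu$. The function $([\Lambda,\Phi'],\Phi)$ is regular, because $\fu$ is
isotropic and contains the principal part of $\Phi$. Since
$[\Lambda,\omega']=0$, equation (\ref{grading}) gives
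$$([\Lambda,E-\omega'],\Phi)=(\Lambda,[E,\Phi])=(\Lambda,\Phi).$$
This is also regular, because $\Lambda$ is orthogonal to $\fu$.

\smallskip
{\it The integrands are non negative.} Let $s\ne0$ with
$s\alpha(\Lambda)\in i\R$. The function $\Ad D(s)^{-1}\Phi(s)$ is a real
rational function of $s^h$, and $s^h$ is real. So Lemma \ref{sign} (ii)
applies to $\Phi(s)$. It gives $w_\alpha(s)\ge0$, with equality only if
$\Phi_\alpha(s)=0$.

\smallskip
Now (\ref{identity}) forces $\Phi_\alpha=0$ for all $\alpha$. Hence $\Phi$
has no pole, and $RE$ is regular on $Z$. By Lemma \ref{perron} (ii), one of
the coordinates of $E$ is
$$\frac{\ell(D(\zeta)F(s))}{\ell(F(s))}=\zeta^{|\mu|}\,\frac{P(\zeta s)}{P(s)}.$$
The numerator $P(\zeta s)$ does not vanish on $\Sigma$. So $P$ divides $R$,
and $R=0$.
\end{proo}

\subsection{Proof of Theorem \ref{main1}}

Let $\mathcal S\subset\cU$ be the set of real monic polynomials of degree $m$
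with all their roots in $\Sigma$. It is open in $\R^m$. It is contractible,
since $\Sigma$ is convex and all the roots can be moved linearly to $1$. By
Propositions \ref{finite} and \ref{etale}, the real points of $M$ over
$\mathcal S$ form a finite covering of $\mathcal S$. By Proposition
\ref{degree}, it has $N_m(\mu,\nu)$ sheets. This number is also the degree of
the finite map $\overline M\to\PP^m$, so the complex fibres contain no other
point. With Lemma \ref{dictionary}, this proves the second assertion.

For the first one, let $F\in M$ correspond to $f$. The polynomial $\Wr(F)$ is
a limit of elements of $\mathcal S$. The Wronski map is open, being a
holomorphic map with finite fibres between manifolds of the same dimension.
So $F$ is a limit of real points, and it is real. \hfill$\square$

\section{Quivers and positive configurations}

In this section we define positive configurations and prove Theorem
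\ref{main2}. The divisors are encoded by a product of polynomial matrices,
each of which drops to rank one at a single point. For projective spaces
these factors are, up to a scalar, the curls of Lam and Pylyavskyy
\cite{LP}. Roots now refer to the torus $T$ again.

\subsection{Elementary loops}

Let $\omega_-$ be the lowest weight of $V$. A maximal chain from $\omega$ to
$\omega_-$ in the classical Hasse diagram, with labels $i_1,\dots,i_n$, gives
a reduced expression $w=s_{i_n}\cdots s_{i_1}$ of the shortest element such
that $w\omega=\omega_-$. Here $n=\dim X$, and any two of these expressions
differ by commutations. The vertices of the quiver $Q_X$ of
\cite[2.4]{CMP} are the occurrences of the letters in such an expression. We
denote by $(i,l)$ the $l$-th occurrence of $i$ along the chain.

Given positive weights $t=(t_b)_{b\in Q_X}$, put
$$u(t)=\exp(t_ny_{i_n})\cdots\exp(t_1y_{i_1}),\qquad
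\ell_t=v_{\omega_-}^*\circ u(t),$$
where each factor carries the weight of its vertex. This does not depend on
the chain. By (\ref{action}) we have $\ell_t(v_\mu)>0$ for all $\mu$, and
$\ell_t(v_\omega)=\prod t_b$. The map $t\mapsto u(t)$ is injective with values
in $U^-\cap BwB$ \cite{Lus}. So we can write uniquely
\begin{equation}\label{bruhat}
u(t)=b\,\dot w\,a^{-1},\qquad b\in B,\quad a\in\exp(\fn),
\end{equation}
where $\fn=\fn_{[v_\omega]}$ and $\dot w$ is a fixed real lift of $w$. Then
$\ell_t$ is proportional to $v_\omega^*\circ a^{-1}$. Thus $[\ell_t]$ is a
point of the closed orbit $X^\vee\subset\PP V^*$, which parametrizes the
Schubert divisors.

\begin{lemm}\label{open}
The map $t\mapsto[\ell_t]$ is a homeomorphism from $\R_{>0}^{n}$ onto an open
subset of $X^\vee(\R)$.
\end{lemm}

\begin{proo}
The point $[\ell_t]$ determines $a$. If $t$ and $t'$ give the same $a$, then
$u(t')u(t)^{-1}\in B\cap U^-=\{1\}$. So the map is injective, and we conclude
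by invariance of domain.
\end{proo}

Let $\delta(\mu)$ be the coefficient of $\alpha_p$ in $\omega-\mu$, and put
$Y(\tau)v_\mu=\tau^{\delta(\mu)}v_\mu$. For $\tau\ne0$ this is an element of
$\widehat G$. It acts by $\tau^{-1}$, $1$ and $\tau$ on the three terms of
the decomposition $\g=\fn\oplus\mathfrak l\oplus\fn^-$. For $\tau=0$ it is
the projector $v_\omega\otimes v_\omega^*$.

\begin{defi}\label{positive}
The {\it elementary loop} with parameters $z_0>0$ and $t$ is the real
polynomial matrix
$$k(z)=u(t)\,a\,Y(1-z/z_0)\,a^{-1}.$$
A {\it positive loop} is a product $K=k_m\cdots k_1$ of elementary loops with
parameters $(z_j,t^j)$, where $z_1>\dots>z_m>0$. It defines the linear forms
$$L_j=\ell_{t^j}\circ k_{j-1}(z_j)\cdots k_1(z_j)$$
and the Schubert divisors $H_j=\{L_j=0\}$. We call $(z_j,H_j)_j$ a
{\it positive configuration}.
\end{defi}

The condition $f(z_j)\in H_j$ simply says that $K(z_j)f(z_j)=0$. By Lemma
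\ref{open} and induction on $j$, the positive configurations form an open
subset of $(\R\times X^\vee(\R))^m$.

We need to describe these loops near $z_0$ and near $\infty$. Say that a germ
of matrix function $A$ has a {\it simple drop} at $z_0$ if
$A=\beta'\,Y(1-z/z_0)\,\beta$, where $\beta$ and $\beta'$ are holomorphic
germs with values in $\widehat G$. Then $A(z_0)$ has rank one. We call its row
space $[v_\omega^*\circ\beta(z_0)]\in X^\vee$ the {\it covector} of $A$. A
positive loop has a simple drop at $z_j$ with covector $[L_j]$, and takes
values in $\widehat G$ at all other points of $\C$.

Let $I$ be the group of holomorphic germs $g$ at $\infty$, with values in
$\widehat G$, such that $g(\infty)\in\C^*B$. Let $\pi=\dot wY(z)$.

\begin{lemm}\label{local}
(i) If $A$ and $A'$ have simple drops at $z_0$ with the same covector, then
$A'A^{-1}$ is holomorphic at $z_0$ with values in $\widehat G$.

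(ii) The element $\pi$ normalizes $I$, and every elementary loop belongs to
$\pi I$.
\end{lemm}

\begin{proo}
(i) Put $\tau=1-z/z_0$. We must check that $Y(\tau)\gamma Y(\tau)^{-1}$ is
holomorphic with values in $\widehat G$, when $\gamma$ is such a germ and
$\gamma(z_0)$ fixes $[v_\omega^*]$. Write $\gamma=\gamma(z_0)\exp(\tau c(z))$.
The claim holds for the first factor, since the stabilizer of $[v_\omega^*]$
in $\g$ is $\mathfrak l\oplus\fn^-$. It holds for the second one, since
$\Ad Y(\tau)$ has only a simple pole.

(ii) The element $w$ keeps the positive roots of $\mathfrak l$ positive and
makes those of $\fn$ negative. So $\pi$ permutes the affine root subgroups of
$I$, and normalizes $I$. By (\ref{bruhat}), we have
$k=b\,\pi\,Y(1/z-1/z_0)\,a^{-1}\in I\pi I=\pi I$.
\end{proo}

\subsection{The superpotential}

For a germ $g$ at $0$ with $g(0)\in U^-$, put
$$\cW(g)=\chi_0(g)+\chi_1(g)+\dots+\chi_r(g),$$
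with the notation of Lemma \ref{contract}. Clearly
$\cW(gg')=\cW(g)+\cW(g')$. On elementary loops this function is Rietsch's
mirror superpotential of $X$ \cite{Rie}, with $q=1/z_0$, in the Laurent form
studied in \cite{Spa}. We only use the following properties.

\begin{lemm}\label{proper}
For the elementary loop $k$ with parameters $(z_0,t)$, we have
$$\cW(k)=\sum_{b\in Q_X}t_b+\frac1{z_0}\,
\frac{\ell_t(v_{\omega-\theta})}{\ell_t(v_\omega)}.$$
For fixed $z_0$, this is a positive function of $t\in\R_{>0}^n$ with compact
sublevel sets.
\end{lemm}

\begin{proo}
The factor $u(t)$ contributes $\sum t_b$. Write $a=\exp(c)$ with $c\in\fn$,
and let $c_0$ be the coefficient of $y_0$ in $c$. Let $\Delta$ be the diagonal
matrix with entries $\delta(\mu)$. Then $\Ad(a)\Delta=\Delta+c$, so
$$aY(1-z/z_0)a^{-1}=\exp\big(\log(1-z/z_0)(\Delta+c)\big).$$
This factor contributes $-c_0/z_0$. Moreover
$\ell_t/\ell_t(v_\omega)=v_\omega^*\circ\exp(-c)$ takes the value $-c_0$ on
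$v_{\omega-\theta}$. This proves the formula.

On a sublevel set the $t_b$ are bounded above, and we must bound them below.
Choose a chain from $\omega-\theta$ to $\omega_-$ in the classical Hasse
diagram. Let $\nu$ be a weight on it, cutting it into two parts $A$ and $C$.
All the weights of this chain pair to $-1$ with $\theta$. So the translate of
$A$ by $\theta$ is a chain from $\omega$ to $\nu+\theta$, with the same
labels. Follow it by a chain $S$ from $\nu+\theta$ to $\nu$, then by $C$. We
get a maximal chain, which we use to expand $u(t)$. The letters of $A$ and $C$
send $v_{\omega-\theta}$ to $v_{\omega_-}$, hence
$$\ell_t(v_{\omega-\theta})/\ell_t(v_\omega)\ \ge\ \prod_{b\in S}t_b^{-1}.$$
So the $t_b$ with $b\in S$ are bounded below. If $c_i$ is the coefficient of
$\alpha_i$ in $\omega-\nu$, then $S$ contains the vertices $(i,l)$ with
$c_i-a_i<l\le c_i$. As $\nu$ runs along the chain, $c_i$ takes every value
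from $a_i$ to the total number of occurrences of $i$. Therefore every vertex
belongs to some $S$.
\end{proo}

\subsection{Transversality}

Fix a positive loop $K=k_m\cdots k_1$. Let $P_j\subset G$ be the stabilizer
of $[L_j]$, and $\fu_j$ the nilradical of its Lie algebra.

\begin{prop}\label{transverse}
Let $f$ be a real curve of any type, and let $F\in M'=M_{m'}(\mu',\nu')$ be
the corresponding point. Let $O_j$ be the $P_j$-orbit of $f(z_j)$. Then
evaluation at the points $z_j$ induces a surjection
$$T_FM'\longrightarrow\bigoplus_{j=1}^mT_{f(z_j)}X/T_{f(z_j)}O_j.$$
In particular $\sum_j{\rm codim}\,O_j\le m'$.
\end{prop}

\begin{proo}
A real linear form vanishing on the image is a family of real conormal
vectors $A_j\in\fn_{f(z_j)}\cap\fu_j$. Apply Lemma \ref{higgs} to the
corresponding simple poles at the points $z_j^{1/h}>0$, and put
$\widetilde\Phi(s^h)=\Ad D(s)^{-1}\Phi(s)$. This is a real rational function
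of $z$, with $\widetilde\Phi(z)\in\fn_{f(z)}$. Its poles are simple and
located at the $z_j$, and its residue at $z_j$ is $A_j$ times a nonzero
constant. Since $\Phi$ vanishes at $0$ and $\infty$, the function
$\widetilde\Phi$ is regular there, with values in the Lie algebras of $U^-$
and $U$ respectively. We must prove that $\widetilde\Phi=0$.

For $\kappa\in\R$, consider the real rational matrix
$$K_\kappa=K\exp(\kappa\widetilde\Phi).$$
It depends polynomially on $\kappa$. We have $K_\kappa(0)\in U^-$, and
$K_\kappa\in\pi^mI$ by Lemma \ref{local} (ii).

\smallskip
{\it The matrix $K_\kappa$ has a simple drop at $z_j$.} Put $\tau=1-z/z_j$,
and write $K=\beta'Y(\tau)\beta$ near $z_j$. Let $x(\tau)=\beta f(z)\in X$.
Then $\Ad(\beta)\widetilde\Phi$ takes its values in $\fn_{x(\tau)}$, and its
principal part is $A/\tau$ with $A\in\fn_{x(0)}\cap\fn^-$. Choose a
holomorphic germ $\gamma=1+\tau\xi+O(\tau^2)$ in $G$ such that
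$x(\tau)=\gamma\,x(0)$, and put
$$\Phi_1=\Ad(\gamma)A/\tau=A/\tau+[\xi,A]+O(\tau),\qquad
\Phi_2=\Ad(\beta)\widetilde\Phi-\Phi_1.$$
Then $\Phi_2$ is holomorphic. So is $\Ad(Y(\tau))\Phi_1$, because
$[\xi,A]\in\mathfrak l\oplus\fn^-$. Both $\Phi_1$ and $\Phi_2$ lie in the
abelian algebra $\fn_{x(\tau)}$. Therefore
$$K_\kappa=\beta'\exp\big(\kappa\Ad(Y(\tau))\Phi_1\big)\;Y(\tau)\;
\exp(\kappa\Phi_2)\,\beta,$$
which has the required form.

\smallskip
Let $J$ be the set of $\kappa$ such that $K_\kappa$ is a positive loop with
the same points $z_1,\dots,z_m$. It contains $0$.

\smallskip
{\it The set $J$ is open.} Let $\kappa$ be close to a point of $J$. The
covector of $K_\kappa$ at $z_1$ depends continuously on $\kappa$. By Lemma
\ref{open}, it is the covector of an elementary loop $k_{1,\kappa}$ at $z_1$,
which also depends continuously on $\kappa$. By Lemma \ref{local} (i), the
matrix $K_\kappa k_{1,\kappa}^{-1}$ is holomorphic and invertible at $z_1$.
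It still has simple drops at $z_2,\dots,z_m$, so we can go on in the same
way. After $m$ steps we obtain a holomorphic map
$$K_\kappa\,(k_{m,\kappa}\cdots k_{1,\kappa})^{-1}:\C\to\widehat G.$$
It belongs to $I$ at infinity, so it is constant. Its value lies in
$U^-\cap\C^*B=\{1\}$. Hence $\kappa\in J$.

\smallskip
{\it The set $J$ is closed.} As
$\check K_\kappa=\check K\exp(\kappa\Phi)$, the number $\cW(K_\kappa)$ is an
affine function of $\kappa$. For $\kappa\in J$ it is the sum of the positive
numbers $\cW(k_{j,\kappa})$. By Lemma \ref{proper}, when $\kappa$ stays in a
bounded subset of $J$, the weights of the $k_{j,\kappa}$ stay in a compact
subset of $\R_{>0}^n$. So $J$ is closed.

\smallskip
Thus $J=\R$. The affine function $\cW(K_\kappa)$ is positive on $\R$, so it is
constant. By Lemma \ref{proper} again, the weights stay in a compact set for
all $\kappa\in\R$. For general $z$, the polynomial
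$\kappa\mapsto\exp(\kappa\widetilde\Phi(z))$ is then bounded, hence constant.
So $\widetilde\Phi=0$.
\end{proo}

\subsection{Proof of Theorem \ref{main2}}

Let $M=M_m(\mu,\nu)$ and $s_j=z_j^{1/h}>0$. The conditions $f(z_j)\in H_j$
become the linear equations
\begin{equation}\label{equations}
L_j\big(D(s_j)^{-1}F(s_j)\big)=0,\qquad 1\le j\le m,
\end{equation}
which make sense on $\overline M$.

Let $F\in\overline M$ be a real solution. Removing the common factor of its
coordinates and using Lemma \ref{leading}, we can write $F=s^e\,g(s^h)\,F'$.
Here $g$ is a real polynomial with $g(0)\ne0$, and $F'$ is a real point of
some $M_{m'}(\mu',\nu')$ with $m'\le m-e-h\deg g$. At least $m-\deg g$ of the
equations hold for $F'$, and for these $O_j\subset H_j$. Proposition
\ref{transverse} gives
$$m-\deg g\ \le\ \sum_j{\rm codim}\,O_j\ \le\ m'\ \le\ m-e-h\deg g.$$
So $e=\deg g=0$ and $m'=m$, which means that $F\in M$. Moreover each $O_j$
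has codimension one. The hyperplane section $H_j$ is reduced, hence smooth
along its open orbit $O_j$. So Proposition \ref{transverse} says that the
equations (\ref{equations}) are transverse at $F$.

The space $\overline M(\R)$ is compact, and the parameters of positive loops
form a connected manifold. Therefore the number of real solutions is the same
for all positive configurations. We prove by induction on $m$ that it is at
least $N_m(\mu,\nu)$. This is clear for $m=0$.

Fix a positive loop $K'=k_{m-1}\cdots k_1$ and positive weights $t$. For small
$\epsilon>0$, let $k_m$ have the parameters $(\epsilon^h,t/\epsilon)$. Since
$u(t/\epsilon)=D(\epsilon)^{-1}u(t)D(\epsilon)$, the last equation reads
$$\ell_t\big(\check K'(\epsilon)F(\epsilon)\big)=0.$$
By Lemma \ref{contract} it is analytic at $\epsilon=0$, where it becomes
$\ell_t(F_0)=0$. The other equations do not depend on $\epsilon$.

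Pull the system back by the map $(c,F')\mapsto\Psi_i(c,F')$ of (\ref{psi}).
For $\epsilon=0$ the last equation is $c$ times a nonvanishing function. For
$c=0$ the other ones are the equations defined by $K'$ on
$M_{m-1}(\mu_i,\nu)$. By induction, the system at $\epsilon=0$ has at least
$N_{m-1}(\mu_i,\nu)$ transverse real solutions. They persist for small
$\epsilon$, and give distinct points of $\overline M$. Summing over the arrows
$\mu\to\mu_i$, we get at least $N_m(\mu,\nu)$ real solutions.

Finally, $\overline M$ has degree $N_m(\mu,\nu)$ by Proposition \ref{degree}.
The sum of the degrees of the irreducible components of a linear section is at
most this number \cite[Example 8.4.2]{Ful}. Our real solutions are isolated,
so there is no other solution. \hfill$\square$

\section{Grassmannians and the exceptional minuscule varieties}

We end by making the statements concrete in the most classical case and in the
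exceptional ones.

\subsection{Grassmannians}

Let $X$ be the Grassmannian of $k$-planes in the space of polynomials of
degree less than $n$, so that $h=n$. The weights are the sequences
$0\le\mu_1<\dots<\mu_k<n$. The quantum Pieri rule shows that $\ell_\mu$ is a
Schur polynomial evaluated at $\zeta^{(k-1)/2},\dots,\zeta^{(1-k)/2}$, that is,
$$\ell_\mu=\prod_{i<j}\frac{\sin(\pi(\mu_j-\mu_i)/n)}{\sin(\pi(j-i)/n)}.$$

\begin{exam}
The angle $\pi/h$ cannot be increased in general. For $k=2$ and $n=4$, consider
the points
$$F=ab\,v_{02}+s(a\,v_{03}+b\,v_{12})+s^2v_{13}$$
of $M_2(02,13)$. Here $\Wr(F)=s^2+(a+b)s/\sqrt2+ab$. If its roots are
$e^{\pm i\psi}$ with $0\le\psi\le\pi/2$, then $a$ and $b$ are real exactly
when $\psi\le\pi/4$. They coincide when $\psi=\pi/4$.
\end{exam}

\begin{coro}[Mukhin--Tarasov--Varchenko]
A space of complex polynomials whose Wronskian has only real roots has a basis
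of real polynomials.
\end{coro}

\begin{proo}
After a translation we may assume that the roots are positive. The space is
then a point $F$ of a variety $M=\Omega^\omega\cap\Omega_\nu$ of curves of
degree zero, and $M$ does not depend on $n$ once $n$ is large. As
$n\to\infty$, the number $\ell_\mu$ tends to $\prod(\mu_j-\mu_i)/(j-i)$. So
our Wronski maps $\Wr_n$ converge, locally uniformly on $M$, to the usual monic
Wronskian $\Wr_\infty$. The latter has finite fibres \cite{EH}. An isolated
solution of a square holomorphic system persists under small perturbations, so
there are $F_n\to F$ with $\Wr_n(F_n)=\Wr_\infty(F)$. The $F_n$ are real by
Theorem \ref{main1}, and so is $F$.
\end{proo}

\subsection{The Cayley plane and the Freudenthal variety}

Take $\mu=\omega$ and $\nu=\omega_-$, so that $\Omega^\mu$ and $\Omega_\nu$
are open in $X$.

For the Cayley plane we have $h=12$ and $m=16+12d$. Eliminating the generator
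of degree four from the presentation of the quantum cohomology ring in
\cite[5.1]{CMP} gives
$$H*(H^{*24}-270\,q\,H^{*12}-27\,q^2)=0.$$
So the numbers $n_d=N_m(\omega,\omega_-)$ satisfy
$n_{d+1}=270\,n_d+27\,n_{d-1}$, with $n_{-1}=0$ and $n_0=78$. Our theorems
provide explicit interpolation problems with the following numbers of
solutions, all of them real:
$$\begin{array}{c|ccc}
d&0&1&2\\ \hline
\text{hyperplane conditions}&16&28&40\\
\text{real curves}&78&21060&5688306
\end{array}$$

For the Freudenthal variety we have $h=18$ and $m=27+18d$, and the sector is
$|\arg s|<\pi/18$. In degree zero, any $27$ distinct positive numbers $s_j$
define Schubert divisors
$\sum_\mu\ell_\mu s_j^{|\mu|}v_\mu^*=0$ which meet transversely in $13110$
real points.

\end{document}
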